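\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,d}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\bz}{\bar z_a}
\newcommand{\dbz}{\dot{\bar z}_a}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title[A viscous vortex ring up to the diffusion time]
{Dynamics of a viscous vortex ring up to the diffusion time}
\author{Claude}
\date{Autonomous unpublished manuscript}

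\begin{document}

\begin{abstract}
We consider the axisymmetric Navier--Stokes solution without swirl whose initial vorticity is a circular filament. P.~Zhang and Y.~Zhang proved that, for each $s<1$ and large Reynolds number $\Gamma/\nu$, it stays close to a Gaussian ring moving at the Kelvin--Saffman speed until time $T_{\rm adv}(\Gamma/\nu)^s$. We give a short proof of their theorem, which also extends it to time $c\,T_{\rm adv}\Gamma/\nu$ with a universal $c>0$. The proof uses neither higher-order approximate solutions nor the linearized equation. By symmetrization, the core is essentially no more concentrated than the heat kernel, so it loses energy no faster than the Gaussian ring. Riesz's rearrangement inequality then forces it to be nearly Gaussian.
\end{abstract}
\maketitle

\section{Introduction}

A thin vortex ring in a slightly viscous fluid moves quickly along its axis while its core spreads slowly. We ask for how long the core keeps its Gaussian shape. For axisymmetric flows without swirl, the azimuthal vorticity $\omega=\omega_\theta$ solves
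\begin{equation}\label{eq:NS}
\p_t\omega+\Bigl\{\varphi,\frac\omega r\Bigr\}
=\nu\Bigl(\Delta\omega+\p_r\frac\omega r\Bigr),
\qquad -\operatorname{div}(r^{-1}\nabla\varphi)=\omega,
\qquad x=(r,z)\in\HH=(0,\infty)\times\R,
\end{equation}
with $\omega=\varphi=\p_r\varphi=0$ at $r=0$. Here $\nabla$, $\operatorname{div}$ and $\Delta$ are the planar operators, $\{f,g\}=\p_rf\,\p_zg-\p_zf\,\p_rg$, and the velocity $u=r^{-1}(-\p_z\varphi,\p_r\varphi)$ vanishes at infinity. The initial datum is a filament of circulation $\Gamma>0$. Rescaling time, we take $\Gamma=1$:
\begin{equation}\label{eq:data}
\omega(0)=\delta_{(r_0,z_0)}.
\end{equation}
The Reynolds number is then $1/\nu$, the advection time is $T_{\rm adv}=r_0^2$, and the diffusion time is $T_{\rm dif}=r_0^2/\nu$. The ring is expected to travel at the Kelvin--Saffman speed
\begin{equation}\label{eq:KS}
V(t)=\frac1{4\pi r_0}\Bigl(\log\frac{r_0}{\sqrt{\nu t}}+\frac32\log2+\frac{\gamma_E-1}2\Bigr),
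\end{equation}
where $\gamma_E$ is Euler's constant.

\subsection{Thin rings in ideal and viscous fluids}

Steady thin rings of the Euler equations were constructed by Fraenkel \cite{Fr} and, by maximizing the energy, by Friedman and Turkington \cite{FT}. Abe and Woo \cite{AW} recently derived a speed law for such rings from an energy--Casimir principle. For unsteady inviscid rings, Benedetto, Caglioti and Marchioro \cite{BCM} used the conservation laws to keep the vorticity concentrated, and Guo, Jeong and Zhao \cite{GJZ} obtained the leading-order motion for all times. The viscous formula \eqref{eq:KS} is due to Saffman \cite{Sa}. Fukumoto and Moffatt \cite{FM} computed further terms by matched asymptotics.

\subsection{Filament initial data and long-time results}

Feng and \v Sver\'ak \cite{FS} proved that \eqref{eq:NS}--\eqref{eq:data} has a global solution. Gallay and \v Sver\'ak \cite{GS19} proved uniqueness and Gaussian short-time asymptotics at fixed viscosity. In \cite{GS24} they justified \eqref{eq:KS} as $\nu\to0$ on the interval $t\le T_{\rm adv}\nu^{-s}$, for some small $s>0$. P.~Zhang and Y.~Zhang \cite{ZZ} reached every $s<1$, as Dolce and Gallay \cite{DG} had done for planar dipoles.

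The proof in \cite{ZZ} constructs an approximate solution whose order tends to infinity as $s\to1$. It then finds an approximate functional relation between the stream function and the vorticity, and controls the error by a weighted quadratic energy built from that relation. Our purpose is to prove the theorem without any of these steps.

\subsection{Main result}

\begin{Theorem}\label{thm:main}
There are universal constants $\ve_0\in(0,1/2)$ and $C>0$ with the following property. Let $(r_0,z_0)\in\HH$ and $0<\nu\le1$, and let $\omega$ be the unique axisymmetric mild solution of \eqref{eq:NS}--\eqref{eq:data}. There is a function $\bz\in C([0,\infty))\cap C^1((0,\infty))$ with $\bz(0)=z_0$ such that, whenever $\ve=\sqrt{\nu t}/r_0\in(0,\ve_0]$,
\begin{gather}
\int_\HH\Bigl|\omega(t,r,z)-\frac1{4\pi\nu t}
\exp\Bigl(-\frac{(r-r_0)^2+(z-\bz(t))^2}{4\nu t}\Bigr)\Bigr|\dd r\dd z
\le C\ve|\log\ve|^4,\label{eq:main1}\\
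|\dbz(t)-V(t)|\le Cr_0^{-1}\ve|\log\ve|^5.\label{eq:main2}
\end{gather}
\end{Theorem}

\begin{Remark}
This contains \cite[Theorem 1.1]{ZZ}. Given $s\in(0,1)$, choose $\nu_0$ with $\nu_0^{1-s}\le\min(\ve_0^2r_0^2,1/2)$. For $\nu\le\nu_0$ and $0<t\le\nu^{-s}$ we have $\ve\le\ve_0$. The right side of \eqref{eq:main1} is then at most $C(r_0)\sqrt{\nu t}\,|\log(\nu t)|^N$ with $N=4$, and that of \eqref{eq:main2} is $O((\nu t)^{1/2-\alpha})$ for every $\alpha>0$.
\end{Remark}

\begin{Remark}
Our trajectory $\bz$ is a localized center of vorticity, whereas the one in \cite{ZZ} comes from an asymptotic expansion. By the two $L^1$ estimates, they differ by at most $r_0\ve^2$ times a power of $|\log\ve|$. The methods of \cite{GS24,ZZ} also yield higher-order corrections and weighted $L^2$ bounds. These are not part of \cite[Theorem 1.1]{ZZ}, and we do not recover them.
\end{Remark}

\subsection{Proof strategy and its sources}

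The idea is easiest to see for a planar point vortex. Whatever the incompressible drift, the vorticity is less concentrated than the heat kernel. Its enstrophy is therefore at most that of the heat kernel, and by the energy identity its energy is \emph{at least} that of the heat kernel. By Riesz's inequality its energy is also \emph{at most} that of the heat kernel, with equality only for translates. The Reynolds number plays no role in this argument. We show that for a ring both inequalities hold with errors of size $\ve^2$, up to logarithms. This gives a distance of order $\ve$ to the Gaussian, again up to logarithms.

The closest antecedent is the symmetrization proof of uniqueness for the planar point vortex by Gallagher, Gallay and Lions \cite{GGL}. They combine the comparison with the exact law for the second moment. A ring has no such law, and we use the energy instead.

\smallskip\noindent\textbf{Step 1. Comparison with the heat kernel.}
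In Section~\ref{sec:comp} we apply parabolic symmetrization \cite{Ba,ALT} to $\omega/r$. The geometric input is an isoperimetric inequality for solids of revolution which is an equality for every round torus. We prove it by the transport argument of Knothe and Gromov \cite{Kn,MS}.

\smallskip\noindent\textbf{Step 2. Energy and stability.}
In Section~\ref{sec:err} we bound the kinetic energy from both sides. To turn the energy gap into an $L^1$ distance, we split a truncated parabola off the logarithmic kernel, a device due to Yan and Yao \cite{YY}. We then use the entropy relative to the Gaussian, familiar in this subject from \cite{GW}. As in \cite{BCM}, the impulse controls radial spreading. The first-order curvature terms are odd in the radial direction and vanish on the Gaussian. They are thus bounded by the error itself, and a continuity argument closes.

\smallskip\noindent\textbf{Step 3. The axial motion.}
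In Section~\ref{sec:speed} we read off the speed from the weak form of \eqref{eq:NS}, symmetrized as in \cite{De}. We use a bounded test function because, as emphasized in \cite{GJZ}, a small wake can pull the barycenter away from the core.

\smallskip
Section~\ref{sec:proof} concludes the proof. The results we quote are the fixed-viscosity facts of Section~\ref{sec:sol}, the isoperimetric inequality in $\R^3$, and Riesz's inequality \eqref{eq:riesz}.

\subsection{Notation}

Replacing $\omega$ by $r_0^2\,\omega(r_0^2t,r_0r,z_0+r_0z)$, which leaves $\nu$ unchanged, we assume $(r_0,z_0)=(1,0)$. We use $\tau=\nu t$ as the time variable, except that a dot means $d/dt$. We set
\[
L=\log\frac1\tau,\qquad \rho=40\sqrt{\tau L},\qquad \eta=\tau L^3,\qquad
G(y)=G_\tau(y)=\frac{e^{-|y|^2/4\tau}}{4\pi\tau},\qquad G^b=G(\cdot-b).
\]
The radius $\rho$ makes Gaussian tails negligible: $\int_{|y|>\rho/4}G=\tau^{25}$. In all estimates $\tau\le\tau_0$, where $\tau_0$ is a small universal constant. Constants written $C$, or implied by $\lesssim$ and $O(\cdot)$, are universal. Those written $C_\nu$ may depend on $\nu$. In double integrals, a prime on a density or a vector field means evaluation at the second point.

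For $f\ge0$ on $\R^2$, let $f^*$ be its symmetric decreasing rearrangement. Riesz's inequality \cite[Theorem 3.7]{LL} gives
\begin{equation}\label{eq:riesz}
\int f\,(k*f)\le\int f^*\,(k*f^*)\qquad\text{if }k=k^*.
\end{equation}
We write $f\prec_\delta G$ if $\int_{|y|<R}f^*\le\int_{|y|<R}G+\delta$ for all $R>0$. By the layer-cake formula, this implies
\begin{equation}\label{eq:prec1}
\int U(f^*-G)\le\delta\|U\|_\infty\quad\text{if }U=U^*,
\qquad \int(f-\lam)_+\le\int(G-\lam)_++\delta\quad\text{if }\lam>0.
\end{equation}
If also $f\le1/\tau$, and $\Theta$ is convex with $\Theta(0)=\Theta'(0)=0$, integrating the second inequality against $d\Theta'(\lam)$ over $(0,1/\tau)$ gives
\begin{equation}\label{eq:prec2}
\int\Theta(f)\le\int\Theta(G)+\delta\,\Theta'(1/\tau).
\end{equation}
Finally, if $\|f\|_1\le1$ and $R\ge\sqrt\tau$, then $\log_+(R/|y|)\le\log(R/\sqrt\tau)+\log_+(\sqrt\tau/|y|)$ gives
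\begin{equation}\label{eq:log}
\bigl\|\log_+(R/|\cdot|)*f\bigr\|_\infty\le\log(R/\sqrt\tau)+2\tau\|f\|_\infty .
\end{equation}

\section{Vorticity formulation and basic estimates}\label{sec:basic}

In this section we recall what is known at fixed viscosity and set up the continuity argument.

\subsection{The solution and the Biot--Savart law}\label{sec:sol}

\begin{Proposition}[{\cite[Theorem 1.1, Sections 2.2 and 3]{GS19}}]\label{prop:GS}
For each $\nu>0$ there is a unique mild solution $\omega\in C((0,\infty);L^1\cap L^\infty(\HH))$ of \eqref{eq:NS} which is bounded in $L^1(\HH)$ and tends weakly to $\delta_{(1,0)}$ as $t\to0$. All space-time derivatives of its velocity are bounded on $\R^3$, locally uniformly in $t>0$. Moreover,
\begin{gather}
\omega>0,\qquad \int_\HH\omega\dd x\le1,\qquad \int_\HH r^2\omega\dd x=1,\label{eq:cons}\\
\omega(\tau,x)\le C_\nu\tau^{-1}e^{-|x-(1,0)|^2/8\tau},\label{eq:gauss}\\
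\|\omega(\tau)-G_\tau(\cdot-(1,0))\|_{L^1(\HH)}\le C_\nu\sqrt\tau\,L\qquad(\tau\le1/4).\label{eq:short}
\end{gather}
\end{Proposition}

By interpolation, $q=\omega/r$ is smooth as an axisymmetric function on $\R^3$, and it decays rapidly with all its derivatives, locally uniformly in $\tau>0$. Apart from this, we use \eqref{eq:gauss} and \eqref{eq:short} only in the limit $\tau\to0$ with $\nu$ fixed.

The stream function is $\varphi(x)=\int_\HH K(x,x')\omega(x')\dd x'$, where
\begin{equation}\label{eq:K}
K=\frac{\sqrt{rr'}}{2\pi}F(w),\qquad w=\frac{|x-x'|^2}{rr'},\qquad
F(w)=\int_0^{\pi/2}\frac{\cos2\vartheta\dd\vartheta}{\sqrt{\sin^2\vartheta+w/4}}.
\end{equation}
This elliptic integral has the classical expansion (see \cite[Section 2]{FS})
\begin{equation}\label{eq:Fexp}
F(w)=\log(8/\sqrt w)-2+O(w|\log w|),\qquad w\to0.
\end{equation}

\begin{Lemma}\label{lem:F}
For all $w>0$,
\[
0<-wF'(w)\le(4+w)^{-1/2},\qquad -wF'(w)=\tfrac12+O(\sqrt w),\qquad 0<F(w)\le2w^{-1/2}.
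\]
In particular, $F(w)\le F(w_0)+\frac12\log_+(w_0/w)$ for all $w,w_0>0$.
\end{Lemma}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

\subsection{Volume coordinates, mass and impulse}

The function $q$ satisfies
\begin{equation}\label{eq:q}
r\p_\tau q+\nu^{-1}\{\varphi,q\}=\operatorname{div}(r\nabla q)+2\p_rq.
\end{equation}
The flow preserves the measure $r\dd x$, which is Lebesgue measure in the coordinates
\[
y=(y_1,y_2)=\Bigl(\frac{r^2-1}2,\,z\Bigr),\qquad dy=r\dd x,\qquad q\dd y=\omega\dd x.
\]
We regard $q$ also as a function of $y\in\R^2$, equal to zero for $y_1\le-1/2$. Its norms $\|q\|_p$ and its rearrangement $q^*$ refer to $dy$. Note that
\begin{equation}\label{eq:y1}
y_1=(r-1)+\tfrac12(r-1)^2,\qquad (r-1)^2\le\min(2|y_1|,4y_1^2).
\end{equation}
By \eqref{eq:cons}, a single quantity measures both the loss of mass and the radial spreading:
\[
\kappa:=1-\int r\,q\dd y=\frac12\Bigl(1-\int q\dd y\Bigr)+\frac12\int(r-1)^2q\dd y.
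\]
Since $\int y_1q=\frac12(1-\int q)$, this identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:kappa}
\int(r-1)^2q\dd y\le2\kappa,\qquad 0\le\int y_1q\dd y\le\kappa,\qquad
\Bigl(\int\sqrt r\,q\dd y\Bigr)^2\le1-\kappa.
\end{equation}

\subsection{The Gaussian core and the bootstrap assumption}

We measure the error by
\[
\|f\|_X=\int_{\R^2}(\sqrt\tau+|y_1|)\,|f|\dd y,\qquad
\cN(\tau)=\min_{\zeta\in\R}\|q(\tau)-G^{(0,\zeta)}\|_X.
\]
The minimum exists because the norm tends to its supremum $\|q\|_X+\|G\|_X$ as $|\zeta|\to\infty$. The norm is continuous in $\tau>0$ uniformly in $\zeta$, so $\cN$ is continuous. At each time we fix a minimizer $p=(0,\zeta)$.

\emph{In Sections~\ref{sec:comp}--\ref{sec:speed} we assume that, for some $T\le\tau_0$,}
\begin{equation}\label{eq:H}
\cN(\tau)\le\eta=\tau L^3\qquad\text{for all }0<\tau\le T,
\end{equation}
\emph{and all estimates on the solution refer to $0<\tau\le T$.} In particular $\|q-G^p\|_1\le\sqrt\tau L^3$.

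To pass between the two coordinate systems, let
\[
D^Z=\{x:|x-(1,Z)|<\rho\},\qquad g^Z(x)=G(x-(1,Z))\one_{D^Z}(x).
\]

\begin{Lemma}\label{lem:G}
For every $Z\in\R$ we have $\|g^Z/r-G^{(0,Z)}\|_X\lesssim\tau$, where $g^Z/r$ is regarded as a function of $y$. Moreover,
\begin{gather}
E_0(\tau):=\iint\Bigl(\log\frac8{|y-y'|}-2\Bigr)GG'\dd y\dd y'
=\frac12\log\frac8\tau+\frac{\gamma_E}2-2=4\pi V-\frac32,\label{eq:E0}\\
\iint\sqrt{rr'}F(w)\,g^Z(x)g^Z(x')\dd x\dd x'=E_0+O(\rho L).\label{eq:Eg}
\end{gather}
\end{Lemma}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

\section{Comparison with the heat kernel}\label{sec:comp}

In this section we show that $q$ is less concentrated than $G$, up to an error $O(\eta)$.

\subsection{An isoperimetric inequality}

For $A\subset\HH$ put
\[
|A|=\int_Adx,\qquad \sigma(A)=\int_Ar\dd x=\int_Ady,\qquad P(A)=\int_{\p A}r\dd l,
\]
where $dl$ is arc length in the $x$-plane. The solid of revolution generated by $A$ has volume $2\pi\sigma(A)$ and surface area $2\pi P(A)$.

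\begin{Lemma}\label{lem:iso}
If $A$ is a nonempty bounded open set with piecewise smooth boundary and $\bar A\subset\HH$, then
\[
P(A)^2\ge4\pi\frac{\sigma(A)^2}{|A|}\ge4\pi\bigl(2\sigma(A)-|A|\bigr)
=4\pi\int_A\Bigl(2-\frac1r\Bigr)dy .
\]
\end{Lemma}
\begin{proof}
Only the first inequality needs proof. Let $\ell(r)$ be the length of the slice $\{z:(r,z)\in A\}$, and define $\xi(r)\in[-1,1]$ by
\[
\int_{-1}^{\xi(r)}2\sqrt{1-v^2}\dd v=\frac\pi{|A|}\int_0^r\ell .
\]
The function $\xi$ is continuous, nondecreasing, and locally Lipschitz where $|\xi|<1$. It is therefore absolutely continuous, and $2\sqrt{1-\xi^2}\,\xi'=\pi\ell/|A|$ almost everywhere. In particular $\int\xi\ell\dd r=\frac{|A|}\pi\int_{-1}^12v\sqrt{1-v^2}\dd v=0$.

The outer unit normal $n$ satisfies $1\ge\xi n_r+\sqrt{1-\xi^2}\,|n_z|$. Multiply by $r$ and integrate over $\p A$. For the first term use the divergence theorem, and for the second note that every nonempty slice has at least two endpoints. This gives
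\[
P(A)\ge\int(r\xi)'\ell\dd r+\int_{\{\ell>0\}}2r\sqrt{1-\xi^2}\dd r
=\int_{\{\ell>0\}}r\bigl(\xi'\ell+2\sqrt{1-\xi^2}\bigr)dr.
\]
By the arithmetic--geometric mean inequality, the last bracket is at least $2\ell\sqrt{\pi/|A|}$. Since $\int r\ell\dd r=\sigma(A)$, the lemma follows.
\end{proof}

For $\lam>0$ let $A_\lam=\{x\in\HH:q(\tau,x)>\lam\}$, $a_\lam=\sigma(A_\lam)$ and $P_\lam=P(A_\lam)$. The sets $A_\lam$ are bounded. We use $P_\lam$ only when $\lam$ is a regular value of $q$ on $\R^3$. By Sard's theorem, these values form an open set of full measure in $(0,\infty)$.

\begin{Lemma}\label{lem:deficit}
We have $\int_0^\infty(4\pi a_\lam-P_\lam^2)_+\dd\lam\lesssim\eta$.
\end{Lemma}
\begin{proof}
Let $\lam$ be a regular value with $P_\lam^2<4\pi a_\lam$. The isoperimetric inequality in $\R^3$ gives $a_\lam^{2/3}\lesssim P_\lam$, so $a_\lam,P_\lam\lesssim1$.

We first cut $A_\lam$ away from the axis. Let $v=\sigma(A_\lam\cap\{r<1/2\})\le4\int_{A_\lam}(r-1)^2dy$. The slices of $A_\lam$ satisfy $\int_{1/4}^{1/2}r\ell\dd r\le v$. So we can choose $r_1\in(1/4,1/2)$ such that $r_1\ell(r_1)\le4v$ and the line $r=r_1$ is transverse to $\p A_\lam$. The set $A=A_\lam\cap\{r>r_1\}$ has $P(A)\le P_\lam+4v$, and hence $P(A)^2\le P_\lam^2+Cv$. For $r>1/4$,
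\[
2-\frac1r=1+y_1-\Bigl(\frac12+\frac1r\Bigr)(r-1)^2\ge1+y_1-5(r-1)^2,
\]
and the last expression is negative for $0<r<1/2$. Lemma~\ref{lem:iso} thus gives $P(A)^2\ge4\pi\int_{A_\lam}(1+y_1-5(r-1)^2)\dd y$. We conclude that, for every regular value,
\[
(4\pi a_\lam-P_\lam^2)_+\lesssim\Bigl|\int_{A_\lam}y_1\dd y\Bigr|+\int_{A_\lam}(r-1)^2dy.
\]
The integral of $y_1$ over the disc $\{G^p>\lam\}$ vanishes, and $\int_0^\infty|\one_{\{q>\lam\}}-\one_{\{G^p>\lam\}}|\dd\lam=|q-G^p|$. Integrating in $\lam$ and using \eqref{eq:y1}, we obtain the bound
\[
\int|y_1||q-G^p|+\int(r-1)^2q\le3\int|y_1||q-G^p|+4\int y_1^2G\le3\eta+8\tau.\qedhere
\]
\end{proof}

\subsection{Symmetrization}

The next lemma is the classical symmetrization inequality of \cite{Ba,ALT} in a dual form. The factor $\nu^{-1}$ in \eqref{eq:q} disappears at this point.

\begin{Lemma}\label{lem:sym}
Let $\Phi(\tau,a)=\int_0^a\phi(\tau,v)\dd v$ for $\tau$ in an open subinterval of $(0,\infty)$. Assume that $\phi$ is smooth for $a>0$ and decreases to $0$ as $a$ increases to $\infty$, and that $\phi$ and $\p_\tau\phi$ are bounded locally uniformly in $\tau$. Then $J(\tau)=\int_0^\infty\Phi(\tau,a_\lam(\tau))\dd\lam$ is locally Lipschitz, and almost everywhere
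\[
J'(\tau)\le\int_0^{\|q\|_\infty}\bigl(\p_\tau\Phi+P_\lam^2\,\p_a^2\Phi\bigr)(\tau,a_\lam)\dd\lam .
\]
\end{Lemma}
\begin{proof}
Let $\lam<\|q\|_\infty$ be a regular value, and integrate \eqref{eq:q} over $A_\lam$. The transport term gives $\nu^{-1}\int_\HH\{\varphi,(q-\lam)_+\}\dd x=0$, since $\varphi$ vanishes on the axis. The last term gives $-2\int(q(0,z)-\lam)_+\dd z\le0$. By the coarea formula, $|\p_\lam a_\lam|=\int_{\p A_\lam\cap\HH}r|\nabla q|^{-1}dl$. The Cauchy--Schwarz inequality then yields
\begin{equation}\label{eq:level}
\int_{A_\lam}\p_\tau q\dd y\le-\int_{\p A_\lam\cap\HH}r|\nabla q|\dd l\le-\frac{P_\lam^2}{|\p_\lam a_\lam|}.
\end{equation}
Approximating from above by regular values, we see that the left side is nonpositive for every $\lam>0$.

We have $\int a_\lam\dd\lam\le1$ and $\int|a_\lam(\tau')-a_\lam(\tau)|\dd\lam\le\|q(\tau')-q(\tau)\|_1$. Hence $J$ is locally Lipschitz, and as $\tau'\downarrow\tau$,
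\[
J(\tau')-J(\tau)=(\tau'-\tau)\int\p_\tau\Phi(\tau,a_\lam(\tau))\dd\lam
+\int\bigl[\Phi(\tau,a_\lam(\tau'))-\Phi(\tau,a_\lam(\tau))\bigr]d\lam+o(\tau'-\tau).
\]
Fix $\tau$ and set $\Theta(v)=\int_0^v\phi(\tau,a_\lam(\tau))\dd\lam$, with $\phi(\tau,0)=\phi(\tau,0+)$. This function is convex and Lipschitz, and $\Theta'(0+)=0$ because $q>0$ on $\HH$. Since $\Phi$ is concave in $a$, the last integral above is at most
\[
\int\Theta'(\lam)\bigl(a_\lam(\tau')-a_\lam(\tau)\bigr)d\lam=\int\bigl[\Theta(q(\tau'))-\Theta(q(\tau))\bigr]dy.
\]
Divide by $\tau'-\tau$. By dominated convergence, the quotient tends to
\[
\int\Theta'(q)\,\p_\tau q\dd y=\int_0^\infty\Bigl(\int_{A_\lam}\p_\tau q\dd y\Bigr)d\Theta'(\lam).
\]
The countably many corners of $\Theta$ do not matter here: $\nabla q$ and $\nabla^2q$ vanish almost everywhere on each level set of $q$, and so does $\p_\tau q$ by \eqref{eq:q}. The measure $d\Theta'$ is nonnegative, and it equals $|\p_a^2\Phi(\tau,a_\lam)|\,|\p_\lam a_\lam|\dd\lam$ on the regular values below $\|q\|_\infty$. Discarding all other values and applying \eqref{eq:level} finishes the proof.
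\end{proof}

\begin{Proposition}\label{prop:comp}
We have $q\prec_{C\eta}G$ and $\|q\|_\infty\le1/\tau$.
\end{Proposition}
\begin{proof}
Fix $\tau_1\le T$. We apply Lemma~\ref{lem:sym} twice on $(0,\tau_1)$.

\smallskip\noindent\textbf{Step 1. The planar heat flow.}
For $R>0$ let
\[
\psi(\tau)=G_{\tau_1-\tau}*\one_{\{|y|<R\}},\qquad \Phi(\tau,a)=\int_{\pi|y|^2<a}\psi(\tau,y)\dd y,
\qquad\text{so that}\quad J=\int\psi\,q^*dy.
\]
The function $\psi$ is radially decreasing and solves the backward heat equation. Thus $\p_\tau\Phi=-4\pi a\,\p_a^2\Phi$ and $-\p_a^2\Phi=|\nabla\psi|/(2\pi|y|)$ at $a=\pi|y|^2$. Lemmas~\ref{lem:sym} and~\ref{lem:deficit} give
\[
J'(\tau)\le C\eta(\tau_1)\sup_y\frac{|\nabla\psi(\tau,y)|}{|y|},
\]
since $\eta$ is increasing on $(0,\tau_0]$.

The time integral of the supremum is bounded by a universal constant. To see this, we may take $R=1$ by scaling. Put $v=\tau_1-\tau$. We have $|\nabla\psi|\lesssim v^{-1/2}$ and $|\nabla^2\psi|\lesssim v^{-2}$ everywhere. For $|y|\le1/2$, differentiating $1-\psi$ gives $|\nabla^2\psi|\le\int_{|y'|>1/2}|\nabla^2G_v|\lesssim v^{-1/2}$. As $\nabla\psi(\tau,0)=0$, the supremum is $O(\min(v^{-1/2},v^{-2}))$, which is integrable over $v>0$.

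Finally, $J(\tau)\le\psi(\tau,0)$, which tends to $\int_{|y|<R}G_{\tau_1}$ as $\tau\to0$, while $J(\tau)\to\int_{|y|<R}q^*(\tau_1)$ as $\tau\to\tau_1$. This proves the first assertion.

\smallskip\noindent\textbf{Step 2. The heat flow in $\R^3$.}
Now let $\Phi(\tau,a)$ be the integral of the heat kernel of $\R^3$ at time $\tau_1-\tau$ over the centered ball of volume $2\pi a$. Then $J$ is the integral of that kernel against the symmetric decreasing rearrangement of $q$ in $\R^3$. If $2\pi I(a)$ denotes the surface area of the ball, then $\p_\tau\Phi=-I(a)^2\p_a^2\Phi$. The isoperimetric inequality says $P_\lam\ge I(a_\lam)$, so $J'\le0$. For any $\lam>0$ it follows that
\[
\|q(\tau_1)\|_\infty=\lim_{\tau\to\tau_1}J(\tau)\le J(\tau_1/2)\le\lam+C\tau_1^{-3/2}\int\bigl(q(\tau_1/2)-\lam\bigr)_+dy.
\]
Take $\lam=\|G_{\tau_1/2}\|_\infty=1/(2\pi\tau_1)$. By Step 1 and \eqref{eq:prec1}, the last integral is $O(\eta(\tau_1))$. The right side is then at most $1/\tau_1$ if $\tau_0$ is small.
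\end{proof}

\section{Estimation of the error}\label{sec:err}

In this section we improve \eqref{eq:H} by comparing the kinetic energy with the truncated planar energy
\[
\cE[f]=\iint\log_+\frac\rho{|y-y'|}\,ff'\dd y\dd y'.
\]

\subsection{Coercivity of the planar energy}

The following statement does not involve the equation.

\begin{Proposition}\label{prop:stab}
Let $\delta\ge\tau$ and $p\in\R^2$. Suppose that
\[
0\le f\le1/\tau,\qquad \int f\le1,\qquad \int_{|y-p|<\rho/4}f\ge0.99,\qquad f\prec_\delta G.
\]
Let $B=\{|y-p|<\rho/2\}$, let $b$ be the barycenter of $f\one_B$, and put $m=1-\int_Bf$ and $h=\|f\one_B-G^b\|_1$. Then
\[
\frac m{20}+\frac{h^2}{2000L}\le\cE[G]-\cE[f]+C\delta\log L.
\]
\end{Proposition}
\begin{proof}
Following \cite{YY}, write
\[
\log_+\frac\rho{|y|}=k(y)+\frac12\Bigl(1-\frac{|y|^2}{\rho^2}\Bigr)_+,\qquad
\cQ[f]=\iint\Bigl(1-\frac{|y-y'|^2}{\rho^2}\Bigr)_+ff'.
\]
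The kernel $k$ is nonnegative and radially nonincreasing, and hence so is $U=k*(f^*+G)$. By \eqref{eq:riesz}, \eqref{eq:prec1} and \eqref{eq:log},
\[
\int f\,(k*f)-\int G\,(k*G)\le\int U(f^*-G)\le C\delta\log L.
\]
Also $\cQ[G]\ge1-8\tau/\rho^2=1-1/(200L)$. It therefore suffices to prove
\begin{equation}\label{eq:Q}
\cQ[f]\le1-\frac1{200L}-\frac m{10}-\frac{h^2}{1000L}+C\delta.
\end{equation}

Let $S=\frac1{4\tau}\int_B|y-b|^2f$. On $B\times B$ the positive part in $\cQ$ can be dropped, so this region contributes exactly $(1-m)^2-(1-m)S/(200L)$. If $y\notin B$, a mass of at least $0.99$ lies at distance at least $\rho/4$ from $y$. The integral in $y'$ is then at most $1-0.99/16\le0.94$, so the rest of $\cQ[f]$ is at most $1.88\,m$. Since $m\le0.01$,
\begin{equation}\label{eq:QS}
\cQ[f]\le1-0.11\,m-\frac{(1-m)S}{200L}.
\end{equation}

We bound $S$ from below using the entropy. Apply \eqref{eq:prec2} to $\Theta(v)=v\log_+(4\pi v)$. Since $\log(4\pi G)=L-|y|^2/4\tau$, we have $\int\Theta(G)=L-1+\tau$. Thus $\int_Bf\log(4\pi f)\le L-1+CL\delta$, and
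\[
\int_Bf\log\frac f{G^b}=\int_Bf\log(4\pi f)-L(1-m)+S\le S-1+Lm+CL\delta.
\]
By the Cauchy--Schwarz inequality and $(\sqrt v-\sqrt{v_0})^2\le v\log(v/v_0)-v+v_0$,
\[
\frac{h^2}4\le\int\bigl(\sqrt{f\one_B}-\sqrt{G^b}\bigr)^2\le\int_Bf\log\frac f{G^b}+m.
\]
These two inequalities give $(1-m)S\ge1+h^2/5-(L+2)m-CL\delta$. Inserting this in \eqref{eq:QS} proves \eqref{eq:Q}.
\end{proof}

\subsection{The kinetic energy}

The quantity $E=\|u\|_{L^2(\R^3)}^2=2\pi\int_\HH\varphi\omega\dd x$ satisfies
\begin{equation}\label{eq:E}
E=\iint\sqrt{rr'}F(w)\,qq'\dd y\dd y',\qquad
\frac{dE}{d\tau}=-4\pi\int_\HH r\omega^2dx=-4\pi\int(1+2y_1)q^2dy,
\end{equation}
by \eqref{eq:K} and the energy identity for smooth solutions.

\begin{Lemma}\label{lem:lower}
We have $E\ge E_0-C\eta$.
\end{Lemma}
\begin{proof}
Proposition~\ref{prop:comp} and \eqref{eq:prec2} give $\int q^2\le\int G^2+CL^3$. Since $G^p$ is even in $y_1$,
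\[
\Bigl|\int y_1q^2\Bigr|=\Bigl|\int y_1(q-G^p)(q+G^p)\Bigr|\le\frac{2\eta}\tau=2L^3.
\]
As $dE_0/d\tau=-1/(2\tau)=-4\pi\int G^2$, we get $\frac d{d\tau}(E-E_0)\ge-CL^3$. The integral of $L^3$ from $0$ to $\tau$ is $O(\eta)$. It remains to check that $\liminf_{\tau\to0}(E-E_0)\ge0$.

The kernel in \eqref{eq:E} is positive, so we may restrict the integral to $D^0\times D^0$, where the kernel is $O(\log(1/|x-x'|))$. By \eqref{eq:gauss}, \eqref{eq:short} and \eqref{eq:log}, replacing $\omega$ there by $g^0$ changes the integral by at most $C_\nu\sqrt\tau L^2$. Hence $E\ge E_0-C_\nu\sqrt\tau L^2$ by \eqref{eq:Eg}.
\end{proof}

\begin{Lemma}\label{lem:upper}
We have $E\le E_0+\cE[q]-\cE[G]-\frac13L\kappa+C\eta\log L$.
\end{Lemma}
\begin{proof}
\textbf{Step 1. A pointwise bound.}
Let $\bar r=(r+r')/2$ and $\theta=(y_1-y_1')^2/|y-y'|^2$. Since $y_1-y_1'=\bar r(r-r')$, the convexity of $v\mapsto v^{-1/2}$ gives
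\[
\frac{|y-y'|}{|x-x'|}=\bigl(1-\theta+\theta\bar r^{-2}\bigr)^{-1/2}\le1+\theta(\bar r-1).
\]
Put $F_0=F(e^2\rho^2)$. By Lemma~\ref{lem:F} and the inequality $\log_+(ev)\le v$,
\[
F(w)\le F_0+\log_+\frac{e\rho\sqrt{rr'}}{|x-x'|}
\le F_0+\log_+\frac\rho{|y-y'|}+\sqrt{rr'}\,\frac{|y-y'|}{|x-x'|}.
\]
Since $\sqrt{rr'}\le\bar r\le1+(y_1+y_1')/2$, it follows that on all of $\HH\times\HH$,
\begin{equation}\label{eq:kernel}
\sqrt{rr'}F(w)\le\sqrt{rr'}F_0+\Bigl(1+\frac{y_1+y_1'}2\Bigr)\log_+\frac\rho{|y-y'|}+rr'+\theta\,rr'(\bar r-1).
\end{equation}

\smallskip\noindent\textbf{Step 2. Integration.}
Integrate \eqref{eq:kernel} against $qq'$. By \eqref{eq:kappa}, the first term contributes at most $(1-\kappa)F_0$. The third contributes $(1-\kappa)^2\le1$. In the fourth we may replace $\bar r$ by $r$, by symmetry, and write
\[
rr'(r-1)=y_1+\tfrac12(r-1)^2+r(r-1)(r'-1).
\]
The last two summands contribute at most $\kappa+2\kappa$, by \eqref{eq:kappa}, $\int r^2q=1$ and the Cauchy--Schwarz inequality. Hence
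\begin{equation}\label{eq:Eup}
E\le F_0+1-(F_0-3)\kappa+\cE[q]+\int y_1q\,(\beta*q),\qquad
\beta(y)=\log_+\frac\rho{|y|}+\frac{y_1^2}{|y|^2}.
\end{equation}
The kernel $\beta$ is even in each coordinate, so the last integral vanishes if $q$ is replaced by $G^p$. It therefore equals
\[
\int y_1(q-G^p)\,(\beta*q)+\int(q-G^p)\,\bigl(\beta*(y_1G^p)\bigr).
\]
By \eqref{eq:log}, $\|\beta*q\|_\infty\lesssim\log L$ and $\|\beta*(y_1G^p)\|_\infty\lesssim\sqrt\tau\log L$. So this sum is $O(\eta\log L)$ by \eqref{eq:H}.

Finally, \eqref{eq:Fexp} gives $F_0+1=\log(8/\rho)-2+O(\tau L^2)$, and in particular $F_0-3\ge L/3$. By \eqref{eq:E0},
\[
\log\frac8\rho-2+\cE[G]=E_0+\iint\log_+\frac{|y-y'|}\rho\,GG'=E_0+O(\tau).
\]
Substituting these facts in \eqref{eq:Eup} proves the lemma.
\end{proof}

\subsection{Improvement of the bootstrap assumption}

\begin{Proposition}\label{prop:improve}
With $B=\{|y-p|<\rho/2\}$, we have
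\[
\cN(\tau)\lesssim\frac{\log L}{\sqrt L}\,\eta,\qquad m:=1-\int_Bq\dd y\lesssim\eta\log L.
\]
\end{Proposition}
\begin{proof}
By \eqref{eq:H} and Proposition~\ref{prop:comp}, we may apply Proposition~\ref{prop:stab} with $f=q$ and $\delta=C\eta$. Combining it with Lemmas~\ref{lem:lower} and~\ref{lem:upper} gives
\begin{equation}\label{eq:gain}
L\kappa+m+\frac{h^2}L\lesssim\eta\log L.
\end{equation}
Put $\eta_1=\eta L^{-1/2}\log L$. Then $\kappa+\sqrt{\kappa m}\lesssim\eta_1$, and $\rho h\lesssim\tau L^{5/2}\sqrt{\log L}\le\eta_1$. By \eqref{eq:y1}, \eqref{eq:kappa} and the Cauchy--Schwarz inequality,
\[
\|q\one_{B^c}\|_X\le\sqrt\tau\,m+\sqrt{2\kappa m}+\kappa\lesssim\eta_1.
\]
Since $(1-m)b_1=\int y_1q-\int_{B^c}y_1q$, this and \eqref{eq:kappa} give $|b_1|\lesssim\eta_1$. In particular $|b_1|\le\sqrt\tau$, and so
\[
\|G^b-G^{(0,b_2)}\|_X\lesssim|b_1|\lesssim\eta_1.
\]
Lastly, $B\subset\{|y_1|\le\rho\}$, so
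\[
\|q\one_B-G^b\|_X\le2\rho h+2\int_{|y_1|>\rho}|y_1|G^b\lesssim\eta_1.
\]
Adding the three bounds gives $\cN\le\|q-G^{(0,b_2)}\|_X\lesssim\eta_1$.
\end{proof}

\section{Estimation of the axial position and speed}\label{sec:speed}

Fix $\chi\in C_c^\infty((1/2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[3/4,3/2]$, and let
\[
M(t,Z)=\int_\HH\chi(r)\arctan(z-Z)\,\omega\dd x.
\]
Since $\omega>0$, we have $\p_ZM<0$, and $M$ has limits of opposite signs as $Z\to\pm\infty$. We define $\bz(t)$ as the unique zero of $M(t,\cdot)$. It is $C^1$ for $t>0$ by the implicit function theorem. By \eqref{eq:short}, $M(t,Z)\to-\arctan Z$ as $t\to0$, so $\bz$ extends continuously with $\bz(0)=0$. We write $D=D^{\bz}$ and $g=g^{\bz}$.

\begin{Lemma}\label{lem:pos}
We have $\|\omega-g\|_{L^1(\HH)}\lesssim\sqrt\tau L^4$.
\end{Lemma}
\begin{proof}
Recall that $p=(0,\zeta)$. On $B$ we have $\chi=1$, and $\int_B\arctan(y_2-\zeta)G^p=0$. By Proposition~\ref{prop:improve},
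\[
|M(t,\zeta)|\le\rho\|q-G^p\|_1+\tfrac\pi2m\lesssim\tau L^4.
\]
The mass in $B$ also gives $-\p_ZM\ge1/4$ for $|Z-\zeta|\le1$. Hence $|\bz-\zeta|\lesssim\tau L^4$, and $\|G^p-G^{(0,\bz)}\|_1\lesssim\sqrt\tau L^4$. Since $\|\omega-g\|_{L^1(\HH)}=\|q-g/r\|_1$, the claim follows from \eqref{eq:H} and Lemma~\ref{lem:G}.
\end{proof}

\begin{Lemma}\label{lem:speed}
If $\nu\le1$, then $|\dbz-V|\lesssim\sqrt\tau L^5$.
\end{Lemma}
\begin{proof}
Let $\Psi=\chi(r)\arctan(z-\bz)$ and $Y=r^{-1}(\p_z\Psi,-\p_r\Psi)$. Differentiating $M(t,\bz(t))=0$ and using \eqref{eq:NS}, we find
\begin{equation}\label{eq:weak}
\dbz\int\omega\,\p_z\Psi\dd x=\int\omega\,Y\cdot\nabla\varphi\dd x+\nu\int\omega\,(\Delta\Psi-r^{-1}\p_r\Psi)\dd x.
\end{equation}
The functions $\p_z\Psi-1$ and $\Delta\Psi-r^{-1}\p_r\Psi$ are bounded on $\HH$ and are $O(\rho)$ on $D$. By Lemma~\ref{lem:pos}, the first integral in \eqref{eq:weak} is $1+O(\sqrt\tau L^4)$ and the last is $O(\sqrt\tau L^4)$.

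Differentiating \eqref{eq:K} and symmetrizing in $x$ and $x'$, we write the middle integral as $\frac1{4\pi}\iint\cH\,\omega\omega'\dd x\dd x'$, where
\[
\cH=\sqrt{rr'}\Bigl[\Bigl(\frac{F(w)}2-wF'(w)\Bigr)\Bigl(\frac{Y_1(x)}r+\frac{Y_1(x')}{r'}\Bigr)
+2wF'(w)\frac{(Y(x)-Y(x'))\cdot(x-x')}{|x-x'|^2}\Bigr].
\]
The field $Y$ is bounded, Lipschitz, and supported in $1/2\le r\le2$. If $r\le2$ and $r'\ge4$, then $w\ge r'/8$, and Lemma~\ref{lem:F} shows that $\cH$ is bounded. If $r,r'\le4$, then $w\ge|x-x'|^2/16$. By symmetry and Lemma~\ref{lem:F}, we thus have everywhere
\[
|\cH|\lesssim1+\one_{\{r,r'\le4\}}\log_+\frac1{|x-x'|}.
\]
Since $\omega\le4/\tau$ for $r\le4$, \eqref{eq:log} and Lemma~\ref{lem:pos} give $\iint\cH\,(\omega\omega'-gg')=O(\sqrt\tau L^5)$.

On $D$ we have $Y_2=0$, $Y_1=1+O(\rho)$ and $\nabla Y_1=(-1,0)+O(\rho)$. On $D\times D$ we have $-wF'(w)=\frac12+O(\rho)$, and therefore
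\[
\cH=(1+O(\rho))\Bigl(\sqrt{rr'}F(w)+1+\frac{(r-r')^2}{|x-x'|^2}\Bigr).
\]
The last fraction has mean $1/2$ with respect to $gg'$, by rotational symmetry. So Lemma~\ref{lem:G} gives $\iint\cH\,gg'=E_0+\frac32+O(\rho L)=4\pi V+O(\rho L)$. Since $V=O(L)$, the lemma follows from \eqref{eq:weak}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose the universal constant $\tau_0$ so small that all the preceding estimates apply and that the bound in Proposition~\ref{prop:improve} implies $\cN\le\eta/2$. Fix $\nu\in(0,1]$.

\smallskip\noindent\textbf{Step 1. Starting the bootstrap.}
By Lemma~\ref{lem:G}, \eqref{eq:gauss} and \eqref{eq:short},
\[
\cN(\tau)\le\|q-g^0/r\|_X+C\tau
\lesssim\rho\|\omega-g^0\|_{L^1(D^0)}+\int_{\HH\setminus D^0}(1+r^2)\omega\dd x+\tau
\le C_\nu\tau L^{3/2}.
\]
Hence \eqref{eq:H} holds for some $T>0$, which may depend on $\nu$.

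\smallskip\noindent\textbf{Step 2. Continuation.}
Since $\cN$ is continuous, there is a largest $T\le\tau_0$ for which \eqref{eq:H} holds. Proposition~\ref{prop:improve} gives $\cN(T)\le\eta(T)/2$, so continuity forces $T=\tau_0$.

\smallskip\noindent\textbf{Step 3. Conclusion.}
Lemmas~\ref{lem:pos} and~\ref{lem:speed} now hold for all $\tau\le\tau_0$. The function $g$ differs from the full Gaussian by less than $\tau$ in $L^1$. Since $\tau=\ve^2$, this proves \eqref{eq:main1} and \eqref{eq:main2} for $(r_0,z_0)=(1,0)$, with $\ve_0=\sqrt{\tau_0}$. The general case follows by scaling, with the trajectory $z_0+r_0\bz(t/r_0^2)$.
\end{proof}

\appendix
\section{Auxiliary proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:F}]
We have
\[
-wF'(w)=\frac w8\int_0^{\pi/2}\frac{\cos2\vartheta\dd\vartheta}{(\sin^2\vartheta+w/4)^{3/2}}.
\]
Pairing $\vartheta$ with $\pi/2-\vartheta$ shows that this is positive. If $\cos2\vartheta$ is replaced by $\cos\vartheta$, the right side equals $(4+w)^{-1/2}$. Since $0\le\cos\vartheta-\cos2\vartheta\le2\sin^2\vartheta$, the replacement increases it by an amount between $0$ and $\frac w4\int_0^{\pi/2}(w/4)^{-1/2}d\vartheta\le\sqrt w$. This proves the bounds on $wF'$. Those on $F$ follow by integration, since $F(\infty)=0$.
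\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
We may take $Z=0$. On $D^0$ we have $y_1^2=(r-1)^2+O(|r-1|^3)$ and $|r-1|^3\le\tau$. Hence
\[
|rG(y)-g^0(x)|\lesssim\bigl(|r-1|+|r-1|^3/\tau\bigr)g^0(x).
\]
Multiplying by $\sqrt\tau+|y_1|$ and integrating in $x$ gives $O(\tau)$. Outside the image of $D^0$ we have $|y|\ge\rho/2$, and the tail of $G$ contributes $O(\tau)$. This proves the first assertion.

Under the probability measure $GG'\dd y\dd y'$, the variable $|y-y'|^2/8\tau$ has density $e^{-v}$ on $v>0$. Since $\int_0^\infty e^{-v}\log v\dd v=-\gamma_E$, we get \eqref{eq:E0}. On $D^0\times D^0$, \eqref{eq:Fexp} gives $\sqrt{rr'}F(w)=(1+O(\rho))(\log(8/|x-x'|)-2)$. Truncating the Gaussians changes the integral in \eqref{eq:E0} by $O(\tau)$, and \eqref{eq:Eg} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} K.~Abe and K.~Woo, \emph{The Kelvin--Hicks formula from the energy--Casimir principle}, arXiv:2611.32919.

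\bibitem{ALT} A.~Alvino, G.~Trombetti and P.-L.~Lions, \emph{Comparison results for elliptic and parabolic equations via Schwarz symmetrization}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{7} (1990), 37--65.

\bibitem{Ba} C.~Bandle, \emph{On symmetrizations in parabolic equations}, J. Analyse Math. \textbf{30} (1976), 98--112.

\bibitem{BCM} D.~Benedetto, E.~Caglioti and C.~Marchioro, \emph{On the motion of a vortex ring with a sharply concentrated vorticity}, Math. Methods Appl. Sci. \textbf{23} (2000), 147--168.

\bibitem{De} J.-M.~Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. \textbf{4} (1991), 553--586.

\bibitem{DG} M.~Dolce and Th.~Gallay, \emph{The long way of a viscous vortex dipole}, arXiv:2407.13562.

\bibitem{FS} H.~Feng and V.~\v Sver\'ak, \emph{On the Cauchy problem for axi-symmetric vortex rings}, Arch. Ration. Mech. Anal. \textbf{215} (2015), 89--123.

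\bibitem{Fr} L.~E.~Fraenkel, \emph{On steady vortex rings of small cross-section in an ideal fluid}, Proc. Roy. Soc. London Ser. A \textbf{316} (1970), 29--62.

\bibitem{FT} A.~Friedman and B.~Turkington, \emph{Vortex rings: existence and asymptotic estimates}, Trans. Amer. Math. Soc. \textbf{268} (1981), 1--37.

\bibitem{FM} Y.~Fukumoto and H.~K.~Moffatt, \emph{Motion and expansion of a viscous vortex ring. Part 1}, J. Fluid Mech. \textbf{417} (2000), 1--45.

\bibitem{GGL} I.~Gallagher, Th.~Gallay and P.-L.~Lions, \emph{On the uniqueness of the solution of the two-dimensional Navier--Stokes equation with a Dirac mass as initial vorticity}, Math. Nachr. \textbf{278} (2005), 1665--1672.

\bibitem{GS19} Th.~Gallay and V.~\v Sver\'ak, \emph{Uniqueness of axisymmetric viscous flows originating from circular vortex filaments}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019), 1025--1071; arXiv:1609.02030.

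\bibitem{GS24} Th.~Gallay and V.~\v Sver\'ak, \emph{Vanishing viscosity limit for axisymmetric vortex rings}, Invent. Math. \textbf{237} (2024), 275--348.

\bibitem{GW} Th.~Gallay and C.~E.~Wayne, \emph{Global stability of vortex solutions of the two-dimensional Navier--Stokes equation}, Comm. Math. Phys. \textbf{255} (2005), 97--129.

\bibitem{GJZ} D.~Guo, I.-J.~Jeong and L.~Zhao, \emph{Global dynamics of a single vortex ring}, arXiv:2602.20131.

\bibitem{Kn} H.~Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. \textbf{4} (1957), 39--52.

\bibitem{LL} E.~H.~Lieb and M.~Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{MS} V.~D.~Milman and G.~Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, with an appendix by M.~Gromov, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{Sa} P.~G.~Saffman, \emph{The velocity of viscous vortex rings}, Stud. Appl. Math. \textbf{49} (1970), 371--380.

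\bibitem{YY} X.~Yan and Y.~Yao, \emph{Sharp stability for the interaction energy}, Arch. Ration. Mech. Anal. \textbf{246} (2022), 603--629; arXiv:2008.07502.

\bibitem{ZZ} P.~Zhang and Y.~Zhang, \emph{Dynamics of a single 3D vortex ring}, arXiv preprint, November 2026.

\end{thebibliography}
\end{document}
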